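\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ext}{{\rm ext}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Time-Dependent GL Equations from BdG Dynamics]{Derivation of the time-dependent Ginzburg--Landau equations from Bogoliubov--de Gennes dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

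\begin{abstract}
We derive the time-dependent Ginzburg--Landau system, including its equation for the electromagnetic field, from the Bogoliubov--de Gennes and Maxwell equations for a lattice superconductor whose electrons can tunnel into normal reservoirs. The microscopic evolution is unitary and contains no damping term. At a distance of order $h^2$ from the critical temperature, it follows any smooth periodic solution of the Ginzburg--Landau system for times of order $h^{-2}$, with relative error $O(h)$. For homogeneous states we also determine how large the tunneling rate $\nu$ has to be. The Ginzburg--Landau equation holds for $\nu\gg h$, it is replaced by the Kramer--Watts-Tobin equation for $\nu\sim h$, and the modulus of the order parameter is frozen for $\nu\ll h$.
\end{abstract}

\maketitle

\section{Introduction}

The time-dependent Ginzburg--Landau (GL) equations are the standard macroscopic model of a superconductor out of equilibrium. They couple a relaxation equation for the order parameter to Amp\`ere's law. They go back to Schmid \cite{Schmid}, Abrahams and Tsuneto \cite{AT}, and Gor'kov and Eliashberg \cite{GE}, who obtained them for gapless alloys by a formal expansion. Their static counterpart is known to follow from BCS theory. Gor'kov's argument \cite{Gorkov} was made rigorous in \cite{FHSS}, and this result was extended to fields with non-zero flux in \cite{DHM} and, without fields, to critical points in \cite{FHO}. For the dynamics there is an obstruction. Frank, Hainzl, Schlein and Seiringer \cite{FHSchS} proved that the modulus of the order parameter cannot relax along translation-invariant solutions of the Bogoliubov--de Gennes (BdG) equations near the critical temperature; see \cite{HaiSey} for numerical results. They posed the problem of identifying the additional physical effects that lead to a time-dependent GL equation.

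We prove that the exchange of electrons with a normal metal is such an effect. We attach a reservoir of non-interacting electrons to each site of a lattice superconductor, and consider the BdG equation for the whole system, coupled to Maxwell's equations. This is a reversible dynamics. Theorem~\ref{thm:main} states that, near the critical temperature, it is described by the full irreversible GL system. The order parameter and the vector potential may depend on space and time, the magnetic field is self-generated, and all coefficients are determined by the microscopic model. To our knowledge, this system has not previously been derived rigorously from a microscopic evolution.

Theorem~\ref{thm:cross} connects this result with \cite{FHSchS}. For homogeneous states, it identifies the effective dynamics when the tunneling rate tends to zero together with the distance to the critical temperature. The GL equation holds precisely when the rate is large compared with the pair field. When the two are comparable, we obtain the homogeneous form of the equation that Kramer and Watts-Tobin \cite{KWT} derived formally for superconductors with inelastic scattering.

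The idea that pair breaking is needed is due to \cite{GE}, and the model is taken from the physics literature. Tunneling into a normal metal was studied in \cite{McM}, and the use of reservoirs as a source of dissipation goes back to \cite{But}. Formal treatments of a superconductor on a metallic substrate, which are the closest precursors of our work, are given in \cite{Mitra,DC}. Formulas of the type \eqref{eq:S} below are known from the wide-band approximation in quantum transport \cite{JWM}. On the mathematical side, self-consistent dynamics with reservoirs was studied in \cite{CM} for a finite sample with a weak Hartree interaction, and a conservative effective equation was derived from the BdG equations at low density in \cite{HSch}. Our proof of Theorem~\ref{thm:main} follows the residual and stability scheme familiar from amplitude equations \cite{KSM}.

\section{Model and Main Result}

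The superconductor occupies the lattice $\Z^3$. We denote the pair field by $\Delta(x)\in\C$ and the vector potential on the edge from $x$ to $x+e_j$ by $a_j(x)\in\R$, and regard $u=(\Delta,a)$ as a function with values in $\R^5$. On the lattice, $\nabla_j\varphi(x)=\varphi(x+e_j)-\varphi(x)$ and $(\curl a)_{jl}=\nabla_ja_l-\nabla_la_j$ for $j<l$. The kinetic energy at chemical potential $\mu$ is
\[
(\fh_a\phi)(x)=(6-\mu)\phi(x)-\sum_{j=1}^3\Big(e^{-ia_j(x)}\phi(x+e_j)+e^{ia_j(x-e_j)}\phi(x-e_j)\Big).
\]
For $a=0$ it is multiplication by $\xi(k)=6-\mu-2\sum_j\cos k_j$ in Fourier space. We write $\int dk$ for the average over $[-\pi,\pi]^3$. The BdG Hamiltonian of the isolated lattice is the operator
\[
B(u)=\begin{pmatrix}\fh_a&\Delta\\ \overline\Delta&-\fh_{-a}\end{pmatrix}
\quad\text{on }\ell^2(\Z^3;\C^2).
\]

A level that is coupled to a continuum with constant density of states acquires a Lorentzian spectral density
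\[
\rho(E)=\frac{\nu}{\pi(E^2+\nu^2)},
\]
where $\nu>0$ is the tunneling rate. A site together with its reservoir is therefore described by the space $L^2(\R,\rho(E)dE)$, on which the Hamiltonian is multiplication by $E$. The lattice orbital is the constant function $1$, and $P$ denotes the projection onto it. Hopping and pairing act only on these orbitals. The total BdG Hamiltonian is the self-adjoint operator
\[
H(u)=\begin{pmatrix}E+\fh_aP&\Delta P\\ \overline\Delta P&-E-\fh_{-a}P\end{pmatrix}
\quad\text{on }\ell^2(\Z^3;\C^2)\otimes L^2(\R,\rho\,dE).
\]
A state is an operator $0\le\Gamma\le1$ on this space. Its lattice part $S=P\Gamma P$, viewed as an operator on $\ell^2(\Z^3;\C^2)$, determines the pair density and the current,
\[
\alpha(x)=S_{12}(x,x),\qquad J_j(x)=-\Tr\Big(S\,\frac{\partial B(u)}{\partial a_j(x)}\Big).
\]
For an on-site attraction of strength $g>0$, the BdG and Maxwell equations in the temporal gauge read
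\begin{equation}\label{eq:micro}
\begin{gathered}
i\partial_t\Gamma_t=[H(u(t)),\Gamma_t],\qquad \Delta=-g\alpha,\\
\epsilon\,\partial_t^2a+\kappa\curl^*\curl a=J+j^\ext .
\end{gathered}
\end{equation}
Here $\epsilon>0$ is the permittivity, $\kappa>0$ is the inverse permeability and $j^\ext$ is an applied current. The first equation means that $\Gamma_t$ is obtained from $\Gamma_0$ by conjugation with the unitary propagator of $H(u(t))$. In particular, $\alpha$ and $J$ are bounded a priori. By Duhamel's formula and a contraction argument, \eqref{eq:micro} has a unique global solution with $u\in C([0,\infty);\ell^\infty)$ for all data considered below. It inherits the spatial symmetries of the data.

At temperature $T>0$, let $f(E)=(1+e^{E/T})^{-1}$ and
\[
\omega_n=(2n+1)\pi T+\nu,\qquad \theta(y)=\sum_{n\ge0}\frac{2T}{\omega_n^2+y},\qquad \chi(T)=\int\theta(\xi(k)^2)\,dk .
\]
The function $\chi$ is the static pair susceptibility of the normal state. The critical temperature $T_c$ is the largest solution of $g\chi(T)=1$, and we assume that there is one. For $0<\mu<12$ and any $g>0$, this is the case if $\nu$ is small, and then $\chi'(T_c)<0$; see Section~\ref{sec:cross}. We take
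\begin{equation}\label{eq:T}
T=T_c-\delta h^2
\end{equation}
with a fixed $\delta\in\R$ and a small parameter $h>0$.

The macroscopic variables are $\tau=h^2t$ and $X=hx\in\T^3=\R^3/\Z^3$. With $D=\nabla-2iA$, the time-dependent GL system is
\begin{equation}\label{eq:GL}
\begin{aligned}
\gamma\,\partial_\tau\psi&=\lambda_1D^2\psi+\lambda_2\psi-\lambda_3|\psi|^2\psi,\\
\sigma\,\partial_\tau A&=-\kappa_*\curl\curl A+4\lambda_1\im(\overline\psi D\psi)+J^\ext .
\end{aligned}
\end{equation}
Its coefficients are evaluated at $T=T_c$ and are given by
\begin{gather*}
\lambda_1=\sum_{n\ge0}\int\frac{T(\partial_1\xi)^2\,dk}{(\omega_n^2+\xi^2)^2},\qquad
\lambda_2=-\delta\chi'(T_c),\qquad
\lambda_3=\sum_{n\ge0}\int\frac{2T\,dk}{(\omega_n^2+\xi^2)^2},\\
\gamma=\lim_{z\downarrow0}\int dk\iint\frac{\Lambda(E,E')\rho(E-\xi)\rho(E'+\xi)}{z+i(E-E')}\,dE\,dE',\\
\sigma=-2\pi\int dk\,(\partial_1\xi)^2\int f'(E)\rho(E-\xi)^2\,dE,
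\end{gather*}
where $\Lambda(E,E')=(f(E')-f(E))/(E-E')>0$. Finally, $\kappa_*=\kappa-\chi_{\rm m}$, where $\chi_{\rm m}$ is the orbital magnetic susceptibility of the normal state, defined in \eqref{eq:expJ}.

Given $(\psi,A)$, we define lattice fields $u^h=(\Delta^h,a^h)$ by
\begin{equation}\label{eq:sample}
\Delta^h(t,x)=h\psi(h^2t,hx),\qquad a^h_j(t,x)=h\int_0^1A_j(h^2t,h(x+se_j))\,ds .
\end{equation}
For a smooth function $J^\ext$ we put $j^\ext_j(t,x)=h^3J^\ext_j(h^2t,h(x+e_j/2))$. The initial state is the Gibbs state in the fields $u^h(0)$, that is,
\begin{equation}\label{eq:init}
\Gamma_0=f\big(H(u^h(0))\big),\qquad a(0)=a^h(0),\qquad \partial_ta(0)=0 .
\end{equation}

\begin{theorem}\label{thm:main}
Fix $\mu\in\R$ and $\nu,g,\epsilon>0$ such that $T_c$ exists. There is a $\kappa_0\ge0$ such that the following holds for every $\kappa>\kappa_0$. The numbers $\re\gamma$, $\sigma$, $\kappa_*$, $\lambda_1$ and $\lambda_3$ are positive. Let $(\psi,A)$ be a smooth solution of \eqref{eq:GL} on $[0,\tau_0]\times\T^3$, and let $u=(\Delta,a)$ be given by the solution of \eqref{eq:micro} with \eqref{eq:T} and \eqref{eq:init}. Then there is a constant $C$ such that, for all sufficiently small $h$ with $1/h\in\mathbb N$,
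\begin{equation}\label{eq:claim}
|u(t,x)-u^h(t,x)|+h^{-1}|\nabla(u-u^h)(t,x)|\le Ch^2
\end{equation}
for all $x\in\Z^3$ and $0\le t\le\tau_0h^{-2}$.
\end{theorem}

Thus the order parameter, its gradient and the magnetic field are given by GL theory with an error that is smaller than their natural size by a factor $h$. Neither the solution nor $\tau_0$ has to be small, and $\psi$ may have zeros, so that the creation, motion and annihilation of vortices are covered. The condition on $\kappa$ ensures that the normal state does not generate a magnetic field spontaneously.

A time-dependent gauge transformation brings \eqref{eq:GL} into its usual form with a scalar potential. If that potential is a suitable multiple of $\operatorname{div}A$, the system is semilinear parabolic, so smooth solutions exist locally for all smooth data. The coefficient $\gamma$ is complex in general and real at half filling, $\mu=6$. For constant $\psi$ and $A=0$, the first equation in \eqref{eq:GL} is the one shown in \cite{FHSchS} to fail for an isolated system. The proof there rests on the conservation of the spectrum of $\Gamma_t$. This conservation law still holds here, but it does not apply to the lattice part $S_t$.

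We point out the limits of the result. It starts from the BdG equations and not from the many-body problem. The rate $\nu$ is arbitrary but independent of $h$. Since $A$ is periodic, the net flux through a period cell is zero.

\begin{proof}
There are five steps. The letters $C$ and $c$ denote positive constants that do not depend on $h$, and are uniform for $T$ near $T_c$.

{\it Step 1.} We first eliminate the reservoirs. After the reflection $E\mapsto-E$ in the second component we have $H(u)=E+B(u)P$. We set $u(t)=u^h(0)$ for $t<0$, so that $\Gamma_0=f(H_-)$, with $H_-$ the Hamiltonian at negative times. Let $\cU(t',t)$ and $U(t',t)$ be the propagators of $H(u(\cdot))$ and $B(u(\cdot))$, respectively. Since $Pe^{-itE}P=e^{-\nu|t|}P$, Duhamel's formula shows that $e^{\nu|t-t'|}P\,\cU(t',t)P$ solves the integral equation for $U(t',t)$. Hence
\begin{equation}\label{eq:PUP}
P\,\cU(t',t)P=e^{-\nu|t-t'|}U(t',t).
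\end{equation}
Fix $t\ge0$ and a vector $\phi$ in the range of $P$. Put $\phi(t')=e^{-\nu(t-t')}U(t',t)\phi$ for $t'\le t$ and $\phi(t')=0$ otherwise. Duhamel's formula, \eqref{eq:PUP} and an integration by parts give the norm limit
\begin{align*}
\Omega:=\lim_{t'\to-\infty}e^{it'E}\cU(t',t)\phi
&=e^{itE}\phi+i\int_{-\infty}^te^{it'E}B(u(t'))\phi(t')\,dt'\\
&=(\nu+iE)\int_\R e^{it'E}\phi(t')\,dt' .
\end{align*}
With $\Phi=\cU(0,t)\phi$ we have $\cU(t',t)\phi=e^{-it'H_-}\Phi$ for $t'<0$. Taking this limit, and then using $|\nu+iE|^2\rho(E)=\nu/\pi$ and Plancherel's theorem, we find
\[
\langle\Phi,e^{isH_-}\Phi\rangle=\langle\Omega,e^{isE}\Omega\rangle=2\nu\int_\R\langle\phi(t'),\phi(t'-s)\rangle\,dt' .
\]
Now $\langle\phi,S_t\phi\rangle=\langle\Phi,f(H_-)\Phi\rangle$ and $f(E)=\frac12-T\int_0^\infty\frac{\sin sE}{\sinh\pi Ts}\,ds$. Fubini's theorem applies because $\Omega$ is a bounded function of $E$. We obtain
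\begin{equation}\label{eq:S}
\begin{aligned}
S_t&=2\nu\int_{-\infty}^te^{-2\nu(t-t')}U(t,t')M_{t'}U(t',t)\,dt',\\
M_t&=\frac12-T\int_0^\infty\frac{e^{-\nu s}}{\sinh\pi Ts}\,\im U(t-s,t)\,ds,
\end{aligned}
\end{equation}
where $\im U=(U-U^*)/2i$. If $u$ does not depend on $t$, then $S=M=f_\nu(B(u))$ with
\begin{equation}\label{eq:fnu}
f_\nu(x)=(\rho*f)(x)=\frac12-x\,\theta(x^2)=\frac12+T\sum_{n\ge0}\sum_\pm\frac1{\pm i\omega_n-x}.
\end{equation}

Formula \eqref{eq:S} defines the response $\cR[u]=(-2\alpha,J)$ for every bounded, piecewise continuous history $u$. Its components are those of $-\Tr(S_t\,\partial B/\partial u(x))$. The following symmetries can be read off from \eqref{eq:S}.
\begin{itemize}
\item[(G)] For time-independent $\varphi$, the map $(\Delta,a)\mapsto(e^{2i\varphi}\Delta,a+\nabla\varphi)$ sends $(\alpha,J)$ to $(e^{2i\varphi}\alpha,J)$.
\item[(L)] $\cR$ commutes with translations, reflections and permutations of the axes. Here $a$ and $J$ change sign when an edge is reversed.
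\item[(C)] For time-independent $u$, the map $(\Delta,a)\mapsto(\overline\Delta,-a)$ sends $(\alpha,J)$ to $(\overline\alpha,-J)$.
\end{itemize}
In particular, $\cR[0]=0$.

{\it Step 2.} We claim that $\cR[u]=\sum_{n\ge1}\cR_n[u,\dots,u]$ if $\sup|u|$ is small, where
\[
\cR_n[u_1,\dots,u_n](t,x)=\int K_n(d\zeta)\big[u_1(t-s_1,x-y_1),\dots,u_n(t-s_n,x-y_n)\big].
\]
Here $\zeta=(s_i,y_i)_{i\le n}\in([0,\infty)\times\Z^3)^n$, and the $K_n$ are symmetric tensor-valued measures with
\begin{equation}\label{eq:Kn}
\int(1+|\zeta|)^6\,|K_n|(d\zeta)\le C^n .
\end{equation}

Let $B_0=B(0)$. For translation-invariant operators consider the submultiplicative norm $\sum_y(1+|y|)^6|Y(y,0)|$. Differentiating the symbol in $k$ shows that this norm is at most $C(1+|t|)^{10}\le Ce^{\nu|t|/2}$ for $Y=e^{itB_0}$. For $Y=\sin tB_0$ it is at most $C|t|e^{\nu|t|/2}$. By \eqref{eq:S}, $S_t-\frac12$ is the integral of
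\[
U(t,t')\,\im U(t'-s,t')\,U(t',t)
\]
against $-2\nu Te^{-\nu\ell}/\sinh\pi Ts$, where $\ell=2(t-t')+s$ is the total length of the three time intervals. Expand the three propagators in Dyson series in the vertex $B(u)-B_0$. In the terms with $m$ vertices, the vertex times range over a set of measure $\ell^m/m!$, and the norms of the free propagators multiply to at most $C^{m+1}e^{\nu\ell/2}$. The singularity at $s=0$ is always compensated. If the middle interval contains a vertex, the measure is at most $s\ell^{m-1}/(m-1)!$. If it does not, the middle factor is $\sin sB_0$. After multiplication by $(1+\ell)^6$ and integration over $t'$ and $s$, these terms therefore contribute at most $C^{m+1}$. Finally, the vertices and $\partial B/\partial u(x)$ have range one, and their entries are linear functions of $\Delta$ or exponentials of a single $a_j$. Since the vertices vanish at $u=0$, only $m\le n$ contributes to $K_n$, and \eqref{eq:Kn} follows. The temperature enters only through $T/\sinh\pi Ts$, so $\partial_TK_n$ obeys the same bound.

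We shall use three consequences of the symmetries. Superscripts $\Delta$ and $a$ denote the two components.
\begin{itemize}
\item[(i)] $\cR_1$ is block diagonal, $\cR_2^\Delta$ contains only terms of type $\Delta a$, and $\cR_2^a$ contains only terms of type $\Delta\Delta$ and $aa$. This is (G) with $\varphi=\pi/2$.
\item[(ii)] $\cR_2$ vanishes on fields that do not depend on $x$. Indeed, for such fields (G) and the inversion $x\mapsto-x$ give $\cR[-u]=-\cR[u]$.
\item[(iii)] The $aa$ part of $\cR_2^a$ vanishes on fields that do not depend on $t$, by (C).
\end{itemize}

With $\cN=\cR-\cR_1$, the system \eqref{eq:micro} becomes $\cL u=\cN[u]+(0,j^\ext)$ for $t\ge0$, where
\[
\cL u=\big(2\Delta/g,\ \epsilon\partial_t^2a+\kappa\curl^*\curl a\big)-\cR_1[u].
\]

{\it Step 3.} Next we invert $\cL$. For $\re z\ge0$ and $q\in[-\pi,\pi]^3$, let $\hat K(z,q)=\int e^{-zs-iq\cdot y}K_1(d\zeta)$. With $p_j=e^{iq_j}-1$, the two blocks of the symbol of $\cL$ are
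\[
\cL^\Delta(z,q)=\frac2g-\hat K^\Delta(z,q),\qquad
\cL^a(z,q)=\epsilon z^2+\kappa(|p|^2-pp^*)-\hat K^a(z,q).
\]
We claim that, for $\beta$ large enough and $\re z\ge\eta:=\beta h^2$ with $\eta\le1$,
\begin{equation}\label{eq:symbol}
|\cL^\Delta v|\ge c\min\{1,|z|+|q|^2\}\,|v|,\qquad |\cL^av|\ge c\,|z|(1+|z|)\,|v| ,
\end{equation}
with $c$ independent of $\beta$.

For $v\in\C^5$, the derivative of $B$ at $u=0$ in the direction $ve^{iq\cdot x}$ maps momentum $k$ to $k+q$ by a $2\times2$ matrix $V(k)$. Summing the squares of the entries of this operator gives $\int\tr V^*V\,dk\ge2|v|^2$. By \eqref{eq:PUP}, the spectral measure of $H(0)$, compressed by $P$, is $\rho(E-B_0)\,dE$. Set
\[
W(E,E')=\int\tr\big[V^*\rho(E-B_0(k+q))\,V\rho(E'-B_0(k))\big]\,dk .
\]
Then $W\ge0$, and $W\ge c|v|^2$ on any bounded set of $(E,E')$. First order perturbation theory around $f(H(0))$ shows that the spatial Fourier transform of $K_1$ has two parts. One is a real point mass at $s=0$ in the $a$ block, which comes from $\partial^2B/\partial a^2$. The other is $\mathsf k(s,q)\,ds$, with
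\[
\langle v,\mathsf k(s,q)v\rangle=i\iint e^{-is(E-E')}\big(f(E')-f(E)\big)W(E,E')\,dE\,dE' .
\]
In each of the two terms, one energy integral is the Fourier transform of a Lorentzian. Thus $\mathsf k$ is continuous and $|\mathsf k(s,q)|\le Ce^{-\nu s}$. By the Riemann--Lebesgue lemma and compactness, $\hat K^\Delta(z,q)\to0$ uniformly as $|z|\to\infty$. Since $\hat K^a$ is bounded, \eqref{eq:symbol} holds for $|z|\ge R$ if $R$ is large.

Taking the Laplace transform, we see that $\hat K(0,q)$ is Hermitian and that $\hat K(z,q)=\hat K(0,q)-z\Sigma(z,q)$, with
\begin{equation}\label{eq:Sigma}
\langle v,\Sigma(z,q)v\rangle=\iint\frac{\Lambda(E,E')W(E,E')}{z+i(E-E')}\,dE\,dE' .
\end{equation}
We have $|\Sigma|\le C$ by \eqref{eq:Kn}. The real part of \eqref{eq:Sigma} is the integral of the non-negative function $\Lambda W$ against a Poisson kernel. Restricting it to $|E'|\le1$ and $|E|\le2R+1$, we get
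\begin{equation}\label{eq:passive}
\re\langle v,\Sigma(z,q)v\rangle\ge c|v|^2\qquad\text{for }|z|\le R,\ \re z>0 .
\end{equation}

It remains to study the static part. Let $G_n=(i\omega_n-\xi)^{-1}$. By \eqref{eq:fnu} and the resolvent identity, $\hat K^\Delta(0,q)$ is the scalar $2\chi_q$, where
\[
\chi_q=2T\sum_{n\ge0}\re\int G_n(k+q)\overline{G_n(k)}\,dk .
\]
Consequently,
\begin{equation}\label{eq:chiq}
\chi(T)-\chi_q=T\sum_{n\ge0}\int|G_n(k+q)-G_n(k)|^2\,dk\ge c|q|^2 ,
\end{equation}
and $\cL^\Delta(0,q)\ge c|q|^2-Ch^2$ by \eqref{eq:T}. The matrix $\hat K^a(0,q)$ annihilates $p$ by (G). Letting $q\to0$ along all directions gives $\hat K^a(0,0)=0$. By inversion symmetry, the matrix with entries $e^{-iq_j/2}\hat K^a_{jl}(0,q)e^{iq_l/2}$ is even in $q$. It is also $C^2$, and hence $\hat K^a(0,q)=O(|q|^2)$. Since this matrix is Hermitian and annihilates $p$, there is a $\kappa_0\ge0$ with
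\begin{equation}\label{eq:kappa0}
\hat K^a(0,q)\le\kappa_0(|p|^2-pp^*).
\end{equation}
So $\cL^a(0,q)\ge0$ for $\kappa>\kappa_0$.

Now let $|z|\le R$ and $\re z\ge\eta$. Since $0<\re z^{-1}\le\eta^{-1}$, these bounds and \eqref{eq:passive} give
\[
\re\langle v,z^{-1}\cL(z,q)v\rangle\ge(c-C/\beta)|v|^2 .
\]
For large $\beta$ this implies $|\cL v|\ge c|z||v|$. In the $\Delta$ block we then also have $|\cL^\Delta(0,q)||v|\le|\cL^\Delta v|+C|z||v|\le C|\cL^\Delta v|$. As $|q|^2\le C(|\cL^\Delta(0,q)|+|z|)$, this proves \eqref{eq:symbol}.

{\it Step 4.} We show that $u^h$ is an approximate solution. Extend $(\psi,A)$ to $\tau<0$ by its value at $\tau=0$. Insert $u^h$ into the series of Step~2 and apply Taylor's formula around $(\tau,X)$, where $\tau=h^2t$, with $X=hx$ for $\alpha(x)$ and $X=h(x+e_j/2)$ for $J_j(x)$. The kink at $\tau=0$ adds an error to $u^h(t-s,\cdot)$ only for $s>t$, and this error is at most $Ch^3s\le Ch^3(1+s)^2/(1+t)$. Hence \eqref{eq:Kn} gives
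\begin{equation}\label{eq:Q}
\cR[u^h]=hQ_1+h^2Q_2+h^3Q_3+O\big(h^4+h^3(1+t)^{-1}\big).
\end{equation}
Here $Q_m$ is a polynomial in $\psi,\overline\psi,A$ and their derivatives at $(\tau,X)$. It is homogeneous of weight $m$, if the fields and $\partial_X$ have weight one and $\partial_\tau$ has weight two. Its coefficients are moments of the $K_n$, and are Lipschitz functions of $T$.

The expansion is valid, with the same $Q_m$, for all smooth fields with bounded derivatives, whether or not they are periodic or solve \eqref{eq:GL}. The map \eqref{eq:sample} commutes with gauge transformations and with the cubic symmetries. Therefore the $Q_m$ inherit (G), (L) and (C). By a gauge transformation we can make the symmetrized spatial derivatives of $A$ of orders $0$, $1$ and $2$ vanish at $(\tau,X)$. It follows that $Q_m$ is a polynomial in
\[
\psi,\quad D_j\psi,\quad(D_jD_l+D_lD_j)\psi,\quad\partial_\tau\psi,
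\]
their complex conjugates, and $\curl A$, $\partial_j\curl A$, $\partial_\tau A$. By invariance under constant gauge transformations, each monomial in $\alpha$ has one more factor $\psi$ than $\overline\psi$, and each monomial in $J$ has equally many. Reflections and permutations of the axes then leave only $\psi$, $D^2\psi$, $|\psi|^2\psi$ and $\partial_\tau\psi$ in $\alpha$. In $J$ they leave only $\re\overline\psi D\psi$, $\im\overline\psi D\psi$, $\curl\curl A$ and $\partial_\tau A$, and the first of these is excluded by (C). Up to the error in \eqref{eq:Q}, we thus have
\begin{align}
-\alpha&=hc_0\psi+h^3\big(c_1D^2\psi-c_2|\psi|^2\psi-c_3\partial_\tau\psi\big),\label{eq:expalpha}\\
J&=h^3\big(c_4\im\overline\psi D\psi+\chi_{\rm m}\curl\curl A-c_5\partial_\tau A\big).\label{eq:expJ}
\end{align}

We identify the constants by testing with special fields. For constant $\Delta$ and $a=0$, \eqref{eq:fnu} gives $-\alpha=\Delta\int\theta(\xi^2+|\Delta|^2)\,dk$. Hence $c_0=\chi(T)$ and $c_2=\lambda_3$. Expanding \eqref{eq:chiq} for small $q$ gives $c_1=\lambda_1$, and \eqref{eq:kappa0} gives $\chi_{\rm m}\le\kappa_0$, so that $\kappa_*>0$. The matrix $\Sigma(0,0)=\int s\,K_1(d\zeta)$ acts as multiplication by $2c_3$ on $\Delta$ and by $c_5$ on $a$. Evaluating \eqref{eq:Sigma} for $v=(\frac12,-\frac i2,0,0,0)$ and $v=(0,0,1,0,0)$ yields $c_3=\gamma$ and $c_5=\sigma$, and \eqref{eq:passive} shows that $\re\gamma>0$ and $\sigma>0$. Finally, on constant fields $u\in\R^5$ the response is the gradient of $-\int\tr F_\nu(B(u;k))\,dk$, where $F_\nu'=f_\nu$ and $B(u;k)$ is the symbol of $B(u)$. For real $\Delta$, the cubic terms are $-8\lambda_1|a|^2\Delta-2\lambda_3\Delta^3$ in $-2\alpha$ and $-2c_4\Delta^2a$ in $J$. Equality of the mixed derivatives gives $c_4=4\lambda_1$.

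We have $\chi(T)-1/g=\lambda_2h^2+O(h^4)$, and in the terms of order $h^3$ we may replace $T$ by $T_c$. Moreover, $\partial_t^2a^h=O(h^5)$ and $\curl^*\curl a^h=h^3\curl\curl A+O(h^4)$. Since $(\psi,A)$ solves \eqref{eq:GL}, the residual $\Res=\cL u^h-\cN[u^h]-(0,j^\ext)$ satisfies
\begin{equation}\label{eq:res}
|\Res(t,x)|\le C\big(h^4+h^3(1+t)^{-1}\big),\qquad 0\le t\le\tau_0h^{-2}.
\end{equation}
The formula for $\Res$ makes sense with $hx$ replaced by any $X\in\T^3$, and $X$-derivatives act only on $\psi$, $A$ and $J^\ext$. The same Taylor expansion therefore shows that $\Res$ is the restriction to $h\Z^3$ of a function on $\T^3$ whose $C^5$ norm obeys \eqref{eq:res}.

{\it Step 5.} The error $w=u-u^h$ vanishes for $t<0$, and for $t\ge0$ it solves
\[
\cL w=F:=\cN[u^h+w]-\cN[u^h]-\Res,
\]
with $w^a(0)=0$ and $\partial_tw^a(0+)=-\partial_ta^h(0+)$. Write $w(t,x)=\sum_q\hat w(t,q)e^{iq\cdot x}$, where $q\in2\pi h\Z^3\cap(-\pi,\pi]^3$. For $t_1\le\tau_0h^{-2}$ and $\langle q\rangle=1+|q|/h$, define
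\begin{align*}
\|w\|_{\infty,m}&=\sum_q\langle q\rangle^m\sup_{t\le t_1}|\hat w(t,q)|,\\
\|w\|_{2,m}&=\sum_q\langle q\rangle^m\Big(\int_0^{t_1}e^{-2\eta t}|\hat w(t,q)|^2dt\Big)^{1/2}.
\end{align*}
We set $F=\Res=0$ for $t<0$, and use the second norm only for functions that vanish for $t<0$. The weight is submultiplicative modulo $2\pi\Z^3$, so $\|vw\|_{r,m}\le\|v\|_{\infty,m}\|w\|_{r,m}$ for $r=2,\infty$. Translations in space and delays in time do not increase these norms, and
\begin{equation}\label{eq:diff}
\begin{aligned}
\|w(\cdot,\cdot-y)-w\|_{r,m}&\le h|y|\,\|w\|_{r,m+1},\\
\|w(\cdot-s,\cdot)-w\|_{r,m}&\le s\,\|\partial_tw\|_{r,m}.
\end{aligned}
\end{equation}
The second bound will be applied only to $w^a$ and $a^h$, which are continuous at $t=0$. Restriction to the lattice can only lower the momentum of a Fourier mode. Hence smoothness and Step~4 give
\[
\|u^h\|_{\infty,2}\le Ch,\qquad\|\partial_ta^h\|_{\infty,1}+\|\Res\|_{\infty,1}+\|\Res\|_{2,1}\le Ch^3 .
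\]

Suppose that
\begin{equation}\label{eq:boot}
\|w\|_{\infty,1}\le h .
\end{equation}
This holds for $t_1=0$. Indeed, $\alpha(0)$ depends only on the fields at negative times, so $w^\Delta(0)=-\frac g2\Res^\Delta(0)$. We will improve \eqref{eq:boot} to $\|w\|_{\infty,1}\le Ch^2$.

Let $Y_1=\|F^\Delta\|_{2,0}$ and $Y_2=\|F^a\|_{2,1}+h^3$. For each $q$, set $F=0$ after $t_1$ and continue $w$ as the solution of the linear Volterra equation $\cL w=F$. Its Laplace transform, indicated by a tilde, is
\[
\tilde w=\cL(z,q)^{-1}\big(\tilde F+\epsilon\,(0,\partial_t\hat w^a(0+,q))\big).
\]
By \eqref{eq:symbol} and the Paley--Wiener theorem, this formula holds for $\re z\ge\eta$. Plancherel's theorem gives
\begin{equation}\label{eq:lin}
\begin{aligned}
h^2\|w^\Delta\|_{2,2}+\beta^{1/2}h^2\|w^\Delta\|_{2,1}&\le CY_1,\\
\beta h^2\|w^a\|_{2,1}+\|\partial_tw^a\|_{2,1}&\le CY_2 .
\end{aligned}
\end{equation}

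We turn to $F$. By \eqref{eq:Kn} and \eqref{eq:boot}, the terms of order three and higher are bounded by $Ch^2\|w\|_{2,1}$ in the norm $\|\cdot\|_{2,1}$. The quadratic terms are $2\cR_2[u^h,w]+\cR_2[w,w]$. By (ii), we may subtract from their integrands the same expressions with $y_1=y_2=0$. We then use \eqref{eq:diff}, and in $\cR_2[w,w]$ we put the $L^2$ norm on the factor that carries the difference. This bounds the $\Delta a$ terms by $Ch^2\|w\|_{2,1}$ in $\|\cdot\|_{2,0}$, and the $\Delta\Delta$ terms by $Ch^2\|w^\Delta\|_{2,2}$ in $\|\cdot\|_{2,1}$. For the $aa$ terms we use (iii) instead, and subtract the expression with $s_1=s_2=0$. This bounds them by $Ch^3\|w^a\|_{2,1}+Ch\|\partial_tw^a\|_{2,1}$ in $\|\cdot\|_{2,1}$. In view of (i) and \eqref{eq:lin}, we arrive at
\begin{align*}
Y_1&\le C\beta^{-1/2}(Y_1+Y_2)+Ch^3,\\
Y_2&\le CY_1+C(\beta^{-1/2}+h)(Y_1+Y_2)+Ch^3,
\end{align*}
with $C$ independent of $\beta$. We fix $\beta$ large and conclude that $Y_1+Y_2\le Ch^3$ for small $h$.

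It remains to pass to the supremum norm. Since $e^{\eta t_1}\le e^{\beta\tau_0}$, the Cauchy--Schwarz inequality gives
\[
\|w^a\|_{\infty,1}\le Ct_1^{1/2}\|\partial_tw^a\|_{2,1}\le Ch^2 .
\]
For the pair field we use the equation $\hat w^\Delta=\frac g2(\hat F^\Delta+\mathsf k^\Delta*\hat w^\Delta)$. By \eqref{eq:boot} we have $\|F\|_{\infty,1}\le Ch^2$. Since $|\mathsf k|\le Ce^{-\nu s}$, the function $\hat K^\Delta$ is bounded and square integrable on the line $\re z=\eta$. By \eqref{eq:symbol}, the $L^2$ norm of $\hat K^\Delta(\cL^\Delta)^{-1}$ on this line is at most $C(h+|q|)^{-1}=Ch^{-1}\langle q\rangle^{-1}$. Laplace inversion and the Cauchy--Schwarz inequality now yield
\[
\|w^\Delta\|_{\infty,1}\le Ch^2+Ch^{-1}Y_1\le Ch^2 .
\]
The norm in \eqref{eq:boot} is continuous in $t_1\ge0$. For small $h$, the improved bound therefore holds up to $t_1=\tau_0h^{-2}$, and it implies \eqref{eq:claim}.
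\end{proof}

\section{Comparison with the Isolated Case}\label{sec:cross}

The order parameter relaxes for every fixed $\nu>0$, while \cite{FHSchS} shows that it does not relax in an isolated homogeneous system. We now locate the transition between the two regimes. As in \cite{FHSchS}, we consider translation-invariant states.

Let $0<\mu<12$, and let $N$ be the density of states, defined by $\int\varphi(\xi(k))\,dk=\int\varphi(\xi)N(\xi)\,d\xi$. As a convolution of three arcsine densities, $N$ is supported in the band $[-\mu,12-\mu]$ and is positive in its interior. It is H\"older continuous, since its Fourier transform is $O(|t|^{-3/2})$. At $\nu=0$ we have $\theta(\xi^2)=\tanh(\xi/2T)/2\xi$. In this case $\chi$ has a negative derivative and decreases from $\infty$ to $0$, so $g\chi(T_*)=1$ for a unique $T_*>0$. The function $\theta$ is smooth for $T>0$ and $\nu,y\ge0$, and decreasing in $\nu$. Hence $T_c=T_c(\nu)$ exists for small $\nu$, satisfies $\chi'(T_c)<0$, and tends to $T_*$ as $\nu\to0$. In this section $\lambda_2$ and $\lambda_3$ denote the values at $\nu=0$, and
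\[
\gamma_1=\frac{\pi N(0)}{8T_*},\qquad\gamma_2=-\frac14\,{\rm p.v.}\!\int\frac{N(\xi)\tanh(\xi/2T_*)}{\xi^2}\,d\xi .
\]

We solve \eqref{eq:micro} with $j^\ext=0$, $T=T_c(\nu)-\delta h^2$ and the initial data \eqref{eq:init} for $u^h(0)=(h\psi_0,0)$, where $\psi_0\in\C$. By symmetry, $a=0$ and $\Delta$ does not depend on $x$. Put $\psi_h(\tau)=h^{-1}\Delta(\tau/h^2)$.

\begin{theorem}\label{thm:cross}
Fix $\tau_0>0$, and let $\nu=\nu(h)>0$ tend to zero as $h\to0$.

{\rm(a)} If $h/\nu\to\vartheta\in[0,\infty)$, then $\psi_h$ converges uniformly on $[0,\tau_0]$ to the solution of
\begin{equation}\label{eq:KWT}
\frac{\gamma_1}{\sqrt{1+\vartheta^2|\psi|^2}}\Big(\partial_\tau\psi+\frac{\vartheta^2}2\psi\,\partial_\tau|\psi|^2\Big)+i\gamma_2\partial_\tau\psi=\lambda_2\psi-\lambda_3|\psi|^2\psi
\end{equation}
with $\psi(0)=\psi_0$.

{\rm(b)} If $\nu\le h$, then for small $h$ and all $\tau\in[0,\tau_0]$,
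\[
\big||\psi_h(\tau)|^2-|\psi_0|^2\big|\le C\big(h^{1/2}+(\nu/h)^{1/2}\big).
\]
\end{theorem}

For $\vartheta=0$, \eqref{eq:KWT} is the GL equation. For $\vartheta>0$, it is the equation of \cite{KWT}, with an additional term $i\gamma_2\partial_\tau\psi$ caused by particle-hole asymmetry. In polar coordinates it gives
\[
\partial_\tau|\psi|=\frac{\gamma_1}{\gamma_1^2+\gamma_2^2}\,\frac{(\lambda_2-\lambda_3|\psi|^2)|\psi|}{\sqrt{1+\vartheta^2|\psi|^2}} .
\]
The relaxation is thus slower than in GL theory by the factor $\sqrt{1+\vartheta^2|\psi|^2}$. For non-stationary data, the condition $\nu\gg h$ is therefore both necessary and sufficient for the GL equation. As $\nu/h\to0$, part (b) reproduces the bound of \cite{FHSchS} on the GL time scale. Its proof adapts their idea of averaging over a thin shell around the Fermi surface.

\begin{proof}
There are four steps. A dot denotes $\partial_t$, and $|\cdot|$ is the Hilbert--Schmidt norm on matrices.

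{\it Step 1.} In Fourier space, $B$, $S$ and $M$ are $2\times2$ matrices that depend on $t$ and $\xi$, and $\tr S=\tr M=1$. Put
\[
R=S-f_\nu(B)=\begin{pmatrix}n&r\\ \overline r&-n\end{pmatrix},\qquad m=M-f_\nu(B).
\]
Differentiating \eqref{eq:S}, we get
\begin{equation}\label{eq:Sdot}
\dot S=-i[B,S]-2\nu(R-m).
\end{equation}
In particular, $\Delta$ is $C^1$ for $t\ge0$. By \eqref{eq:fnu}, $f_\nu(B)=\frac12-\theta(\xi^2+|\Delta|^2)B$. The relation $\Delta=-g\alpha$ thus becomes
\begin{equation}\label{eq:gap}
\int Nr\,d\xi=\Pi(\Delta):=\Big(\int N\theta(\xi^2+|\Delta|^2)\,d\xi-\frac1g\Big)\Delta .
\end{equation}
Let $\cG$ be the real function with $\cG(0)=0$ and $\partial_{\overline\Delta}\cG=-\Pi$. Uniformly for bounded $\psi$,
\begin{align*}
h^{-3}\Pi(h\psi)&\to\lambda_2\psi-\lambda_3|\psi|^2\psi,\\
h^{-4}\cG(h\psi)&\to e(|\psi|):=-\lambda_2|\psi|^2+\tfrac12\lambda_3|\psi|^4,
\end{align*}
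and the derivative of $\Pi$ at $h\psi$ is $O(h^2)$. At $t=0$ we have $\Delta(0)=h\psi_0+g\Pi(h\psi_0)=h\psi_0+O(h^3)$, and hence $R=O(h^3)$.

Choose $K>|\psi_0|$ with $e(K)>e(|\psi_0|)$. Suppose that $|\Delta|\le Kh$ on $[0,t_1]$, where $t_1\le\tau_0h^{-2}$. Constants may depend on $K$ from now on. With $\theta_0=\theta(\xi^2)$, \eqref{eq:Sdot} reads
\begin{equation}\label{eq:bloch}
\begin{aligned}
\dot r&=-2(\nu+i\xi)r+2i\Delta n+\theta_0\dot\Delta+F_1,\\
\dot n&=-2\nu n-2\im(\overline\Delta r)+F_2,
\end{aligned}
\end{equation}
where $|F_1|\le C(h^2|\dot\Delta|+\nu|m|)$ and $|F_2|\le C(h|\dot\Delta|+\nu|m|)$. Define
\[
I^2=\int_0^{t_1}|\dot\Delta|^2dt,\qquad\cE(t)=\int N|R|^2d\xi,\qquad Z^2=\int_0^{t_1}\cE\,dt .
\]
Duhamel's formula gives $|U(t-s,t)-e^{isB(t)}|\le Cs\sup_{t-s\le t'\le t}|\Delta(t')-\Delta(t)|$. We insert this into the formula for $M_t$, and take into account the jump of size $O(h^3)$ at $t=0$. For $m_*(t)=\sup_\xi|m|$, Young's inequality then gives
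\begin{equation}\label{eq:m}
m_*\le Ch,\qquad\|m_*\|_{L^2(0,t_1)}\le C(I+h^3).
\end{equation}

{\it Step 2.} We prove that $|\Delta|\le Kh$ up to time $\tau_0h^{-2}$, and that
\begin{equation}\label{eq:apriori}
\cE\le Ch^4,\qquad\nu Z^2\le Ch^4,\qquad I\le C\big(h^2+h(\nu+h)^{-1/2}Z\big).
\end{equation}

By \eqref{eq:S}, $S$ is an average of unitary conjugates of the matrices $M_{t'}$. By \eqref{eq:m}, its eigenvalues therefore stay in a fixed compact subinterval of $(0,1)$, as do those of $f_\nu(B)$. Let $\Psi$ be a primitive of $-f_\nu^{-1}$. On that interval $c\le\Psi''\le C$. Consider the relative entropy
\[
\cH=\tr\big[\Psi(S)-\Psi(f_\nu(B))+BR\big],
\]
and note that $B=-\Psi'(f_\nu(B))$. Expanding in the eigenbases of $S$ and $B$, as in Klein's inequality, we see that both $\cH$ and $\tr[(\Psi'(S)+B)R]$ lie between $c|R|^2$ and $C|R|^2$, and that $|\Psi'(S)+B|\le C|R|$. The commutator in \eqref{eq:Sdot} does not contribute to the derivative of $\cH$. Hence
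\[
\dot\cH=\tr\big[(\Psi'(S)+B)\dot S+\dot BR\big]\le-c\nu|R|^2+C\nu m_*^2+2\re\big(\overline r\,\dot\Delta\big).
\]
By \eqref{eq:gap}, the integral of the last term against $N$ equals $-\frac d{dt}\cG(\Delta)$. Together with \eqref{eq:m}, this gives
\begin{equation}\label{eq:energy}
\cG(\Delta(t_1))+c\,\cE(t_1)+c\nu Z^2\le\cG(\Delta(0))+Ch^6+C\nu I^2 .
\end{equation}

To bound $I$, put $\nu'=\nu+h$ and write the first equation in \eqref{eq:bloch} as
\[
\dot r=-2(\nu'+i\xi)r+\theta_0\dot\Delta+F_0,\qquad F_0=2hr+2i\Delta n+F_1 .
\]
We solve this equation and insert the result into \eqref{eq:gap}. With $b(t)=\int N\theta_0e^{-2(\nu'+i\xi)t}d\xi$, we find
\begin{equation}\label{eq:volterra}
\begin{aligned}
b*\dot\Delta=\Pi(\Delta)&-\int Ne^{-2(\nu'+i\xi)t}r(0,\xi)\,d\xi\\
&-\int N\int_0^te^{-2(\nu'+i\xi)(t-s)}F_0(s,\xi)\,ds\,d\xi .
\end{aligned}
\end{equation}
The function $z\mapsto\int N\theta_0(z+2i\xi)^{-1}d\xi$ extends continuously to $\re z\ge0$, jointly with $T$ and $\nu\ge0$, because $N$ is H\"older continuous. Its real part is positive for $\re z>0$, and also at $z=-2i\xi_0$ if $\xi_0$ lies in the open band. At the other boundary points $\xi-\xi_0$ has a fixed sign, so the imaginary part does not vanish. At infinity the function behaves like $z^{-1}\int N\theta_0$. Therefore the Laplace transform of $b$ satisfies $|\tilde b(z)|\ge c(1+|z|)^{-1}$ for $\re z\ge0$. By causality and Plancherel's theorem,
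\[
I\le C\|(1+\partial_t)(b*\dot\Delta)\|_{L^2(0,t_1)} .
\]
We apply $1+\partial_t$ to the three terms on the right side of \eqref{eq:volterra}. The first has $L^2$ norm at most $C(h^2+h^2I)$, and the second at most $Ch^3\nu'^{-1/2}$. For the third we use
\[
(1+\omega^2)\int\frac{N(\xi)\,d\xi}{|i\omega+2\nu'+2i\xi|^2}\le\frac C{\nu'}\qquad(\omega\in\R).
\]
By Plancherel's theorem and the Cauchy--Schwarz inequality, its norm is at most
\[
C\nu'^{-1/2}\|F_0\|_{L^2(dt\,Nd\xi)}\le C\nu'^{-1/2}\big(hZ+(h^2+\nu)I+\nu h^3\big).
\]
Since $(h^2+\nu)\nu'^{-1/2}\to0$, the last bound in \eqref{eq:apriori} follows.

That bound gives $\nu I^2\le C\nu h^4+Ch\nu Z^2$, and the second term can be absorbed in \eqref{eq:energy}. Since $\cG\ge-Ch^4$, we obtain the first two bounds in \eqref{eq:apriori}. We also obtain $\cG(\Delta(t_1))\le\cG(\Delta(0))+o(h^4)$. By the choice of $K$, this excludes $|\Delta(t_1)|=Kh$ for small $h$. By continuity we may thus take $t_1=\tau_0h^{-2}$.

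{\it Step 3.} In case (a) we have $h\le C\nu$. Then \eqref{eq:apriori} gives $I\le Ch^2$, which means that $\psi_h$ is bounded in $H^1(0,\tau_0)$. Define
\[
(r_h,n_h)(\tau,\zeta)=\nu h^{-3}(r,n)(\tau/h^2,\nu\zeta).
\]
By \eqref{eq:apriori}, $N(\nu\zeta)^{1/2}(r_h,n_h)$ is bounded in $L^2((0,\tau_0)\times\R)$. Along a subsequence it converges weakly to a limit $N(0)^{1/2}(r_*,n_*)$, while $\psi_h\to\psi$ uniformly and weakly in $H^1$. With a prime denoting $\partial_\tau$, \eqref{eq:bloch} becomes
\begin{equation}\label{eq:scaled}
\begin{aligned}
\frac{h^2}\nu r_h'&=-2(1+i\zeta)r_h+\frac{2ih}\nu\psi_hn_h+\theta_0\psi_h'+h^{-3}F_1,\\
\frac{h^2}\nu n_h'&=-2n_h-\frac{2h}\nu\im(\overline{\psi_h}r_h)+h^{-3}F_2 .
\end{aligned}
\end{equation}
The terms $h^{-3}F_j$ are $O(\nu)$ in $L^2_\tau L^\infty_\zeta$. Moreover, $h^2/\nu\to0$, and $\theta_0\to1/(4T_*)$ for bounded $\zeta$. Passing to the limit in the sense of distributions, we get
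\[
(1+i\zeta)r_*=i\vartheta\psi n_*+\frac{\psi'}{8T_*},\qquad n_*=-\vartheta\im(\overline\psi r_*).
\]
With $\varrho=\sqrt{1+\vartheta^2|\psi|^2}$, the solution is
\begin{equation}\label{eq:nstar}
n_*=\frac\vartheta{8T_*}\,\frac{\zeta\re(\overline\psi\psi')-\im(\overline\psi\psi')}{\zeta^2+\varrho^2}.
\end{equation}

Next, multiply the first equation in \eqref{eq:scaled} by $N(\nu\zeta)/(2+2i\zeta)$ and integrate over $\zeta$. Since $(1+i\zeta)^{-1}\in L^2(\R)$, the left side tends to zero as a distribution in $\tau$. The term with $F_1$ is $O(\nu\log\nu^{-1})$ in $L^2_\tau$. By \eqref{eq:gap}, $\int N(\nu\zeta)r_h\,d\zeta=h^{-3}\Pi(h\psi_h)$. The coefficient of $\psi_h'$ is $\int N\theta_0(2\nu+2i\xi)^{-1}d\xi$, which tends to $\gamma_1+i\gamma_2$. Finally, $N(\nu\zeta)^{1/2}(1+i\zeta)^{-1}$ converges strongly in $L^2$, so we can pass to the limit in the term with $n_h$. The result is
\[
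\lambda_2\psi-\lambda_3|\psi|^2\psi=(\gamma_1+i\gamma_2)\psi'+i\vartheta N(0)\psi\int\frac{n_*\,d\zeta}{1+i\zeta}.
\]
By \eqref{eq:nstar}, the last term equals
\[
\frac{\gamma_1\vartheta^2\psi}{1+\varrho}\Big(\re(\overline\psi\psi')-\frac i\varrho\im(\overline\psi\psi')\Big)
=\frac{\gamma_1}\varrho\big(\psi'+\vartheta^2\psi\re(\overline\psi\psi')\big)-\gamma_1\psi' .
\]
This proves \eqref{eq:KWT}. The left side of \eqref{eq:KWT} is a real-linear function of $\psi'$ with positive definite symmetric part, and it depends smoothly on $\psi$. Hence the solution is unique, and the whole family $\psi_h$ converges.

{\it Step 4.} In case (b) we consider $|\xi|\le h$, and denote the average over this interval by $\langle\cdot\rangle$. There $B=O(h)$, so $S-\frac12$ and $R$ are $O(h)$ by \eqref{eq:S}. Since $N\ge c$ near zero, $\langle|R|\rangle\le Ch^{-1/2}\cE^{1/2}\le Ch^{3/2}$. The quantity $Q=|S-\frac12|^2$ therefore satisfies
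\[
\langle Q\rangle=2\theta(0)^2\big(h^2/3+|\Delta|^2\big)+O(h^{5/2}).
\]
On the other hand, \eqref{eq:Sdot} gives $|\dot Q|\le C\nu h(|R|+m_*)$. We integrate over a time interval of length at most $\tau_0h^{-2}$, and use \eqref{eq:m} and \eqref{eq:apriori}. This yields
\[
|\langle Q\rangle(t)-\langle Q\rangle(0)|\le C\nu\big(h^{-1/2}Z+I+h^3\big)\le Ch^2\big((\nu/h)^{1/2}+h\big).
\]
The last two displays and $\Delta(0)=h\psi_0+O(h^3)$ imply (b).
\end{proof}

\end{document}
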